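# Constructible sheaves are Lagrangian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a non-conic micro-support to every étale sheaf on an affine space of characteristic $p$, and prove that it is Lagrangian for the Artin–Schreier pairing. It is functorial with no transversality or properness assumptions, and it determines the singular support.

The singular support of a constructible sheaf on a manifold is Lagrangian [KS], and so is the characteristic variety of a holonomic $\mathcal D$-module [G]. For étale sheaves, Beilinson [B] constructed the singular support $SS(\mathcal F)$ and proved that it is half-dimensional. Saito [S] supplied multiplicities, and Saito, Xiong and Yang [SXY] related both to microlocalization. In characteristic $p$ two features of the theory on manifolds are missing. Deligne found that $SS(\mathcal F)$ can fail to be Lagrangian. Also, without transversality, the singular supports of two sheaves do not bound that of their tensor product (see 1.6).

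We show that both features hold for a finer invariant, the *phase support* $\Sigma(\mathcal F)$ of a sheaf on a vector space $V$. Over a valued field, $T^*V$ is a disjoint union of unit balls, and $\Sigma(\mathcal F)$ is the union of those on which $\mathcal F$ has nonzero nearby cycles. In place of tangent spaces it has *tangent groups*. These are connected additive subgroups, in general not linear, and they are generically Lagrangian for the Artin–Schreier sheaf of the symplectic form. The cone $SS(\mathcal F)$ is a limit of $\Sigma$ at infinity. We also prove an exact stationary phase formula for arbitrary integral kernels.

The definition imitates the semiclassical wave front set. The closest earlier work is that of Abbes and Saito [AS1], [AS2], who take nearby cycles on a dilatation, find additive sheaves there, and apply the Fourier transform. The stationary phase principle for étale sheaves is Laumon's [L]. Tangent groups are a variant of the $\mu$-stabilizers of Peterzil and Starchenko [PS] (see also [Y]), and the device of passing to a subvariety of least dimension is theirs. Isotropic subgroups for a biextension appear in [P], [Bo], [Da]. Our main technical input is the theory of nearby cycles over valuation rings, in the form given by Hansen and Scholze [HS].

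## 1 Main results

**1.1.** *Conventions.* Fix a prime $p$, a finite field $\Lambda$ of characteristic $\ell\ne p$, and a nontrivial character $\mathbb F_p\to\Lambda^\times$. A sheaf on $X$ is an object of $D(X)=D^b_c(X,\Lambda)$. All functors are derived, and pullbacks along projections are often left out of the notation. We write $\mathbb D$ for Verdier duality and $\mathcal L(f)$ for the Artin–Schreier sheaf of a function $f$. Thus $\mathcal L(f^p)\simeq\mathcal L(f)$.

A *valued field* is always algebraically closed and of characteristic $p$. Its valuation may have any rank and may be trivial. For a tuple $z$ we put $|z|=\max|z_i|$.

Fix a valued field $K$ with valuation ring $O$. Fix also a nontrivially valued, $|K|^+$-saturated extension $\mathbb K$, with valuation ring $\mathbb O$ and residue field $\kappa$. We use three standard facts (see [HHM]).

- Nontrivially valued fields admit quantifier elimination.
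- A cover of a $K$-definable subset of $\mathbb K^m$ by $K$-definable subsets has a finite subcover.
- If $K'\subset\mathbb K$ has finite transcendence degree over $K$, every valued extension of $K'$ of finite transcendence degree embeds in $\mathbb K$ over $K'$.

Put $V=\mathbb A^n$ and $W=T^*V=V\times V^\vee$. For $z=(a,\alpha)$ and $z'=(a',\alpha')$ put $\omega(z,z')=\alpha a'-\alpha'a$ and $z^-=(a,-\alpha)$.

**1.2.** A point $z=(a,\alpha)$ of $W$ acts on sheaves on $V$ by
$$T_z\mathcal F=\tau_a^*\mathcal F\otimes\mathcal L(-\alpha x),\qquad \tau_a(x)=x+a .$$
These functors satisfy the Heisenberg relation
$$T_zT_{z'}\simeq T_{z+z'}\otimes\mathcal L(-\alpha'a)\simeq T_{z'}T_z\otimes\mathcal L(\omega(z,z')).\tag{1.2.1}$$
The twists are trivial when $z,z'$ have values in an algebraically closed field.

Let $\Psi:D(V_{\mathbb K})\to D(V_\kappa)$ be the nearby cycles functor for the model $V_{\mathbb O}$. For $\mathcal F\in D(V_K)$ and $z\in W(\mathbb K)$ put $\Psi_z\mathcal F=\Psi(T_z\mathcal F)$. The **phase support** of $\mathcal F$ is
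$$\Sigma(\mathcal F)=\{z\in W(\mathbb K):\Psi_z\mathcal F\ne0\}.$$
A *cell* is a coset of $W(\mathbb O)$ in $W(\mathbb K)$. If $w\in W(\mathbb O)$ has reduction $\bar w$, then $\Psi_{z+w}\mathcal F\simeq T_{\bar w}\Psi_z\mathcal F$. So $\Sigma(\mathcal F)$ is a union of cells.

Let $\Phi_i$ be the Fourier transform in the $i$-th variable, with kernel $\mathcal L(-x_iy_i)[1]$. Let $\sigma_i$ be the automorphism of $W$ that replaces $(a_i,\alpha_i)$ by $(\alpha_i,-a_i)$. A *partial Fourier transform* $\Phi$ is a composition of functors $\Phi_i$, and $\sigma$ denotes the corresponding composition of the $\sigma_i$.

**Lemma.** *One has*
$$\Sigma(\Phi\mathcal F)=\sigma\Sigma(\mathcal F),\qquad \Sigma(\mathbb D\mathcal F)=\Sigma(\mathcal F)^-,\qquad \Sigma(\mathcal F\boxtimes\mathcal G)=\Sigma(\mathcal F)\times\Sigma(\mathcal G).$$
*For a linear subspace $Y\subset V_K$ one has $\Sigma(\Lambda_Y)=(Y\times Y^\perp)(\mathbb K)+W(\mathbb O)$.*

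The proof is in 2.3.

**1.3.** *Tangent groups.* For a closed subset $Y\subset W_K$ and $z\in W(\mathbb K)$, let $Y_z\subset W_\kappa$ be the special fiber of the closure of $Y_{\mathbb K}-z$ in $W_{\mathbb O}$. This closed subset is the shape of $Y$ inside the cell $c$ of $z$. Another choice of $z\in c$ translates it.

The **tangent group** $H_c$ is the identity component of the reduced algebraic group of translations of $W_\kappa$ that preserve $Y_z$ for every $Y$. The *dimension* $\dim c$ is the least dimension of a closed subset of $W_K$ that meets $c$. Neither notion involves a sheaf.

**Proposition.** *One has $\dim H_c=\dim c$.*

The proof is in 4.1. A connected reduced closed subgroup $H\subset W_\kappa$ is **isotropic** if the sheaf $\mathcal L(\omega(w,\cdot))|_H$ is trivial for every $w\in H(\kappa)$. It is **Lagrangian** if moreover $\dim H=n$. For linear subspaces these words have their usual meaning. A cell is called Lagrangian if its tangent group is.

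**1.4.** Here is the main result.

**Theorem.** *Let $\mathcal F\in D(V_K)$.*

*(i) For every cell $c\subset\Sigma(\mathcal F)$ the group $H_c$ is isotropic, and $\dim c\le n$.*

*(ii) The set $\Sigma(\mathcal F)$ is $K$-definable. It is contained in $Z(\mathbb K)+W(\mathbb O)$ for some closed $Z\subset W_K$ of dimension $\le n$.*

*(iii) If $\mathcal F\ne0$, then $\Sigma(\mathcal F)\neq\emptyset$. For every $z\in\Sigma(\mathcal F)$ and every $b\in\mathbb K$ with $|b|>1$, there is $z'\in\Sigma(\mathcal F)$ with $|z'-z|<|b|$ whose cell is Lagrangian.*

See 4.3–4.5 for the proof. Assertion (iii) takes the place of the statement that every irreducible component is Lagrangian. If $z$ lies in a Lagrangian cell $c\subset\Sigma(\mathcal F)$, then $Z_z$ is a nonempty finite union of cosets of the Lagrangian group $H_c$.

*Example.* Let $\mathcal F=\mathcal L(x^py)$ on $\mathbb A^2$. In the coordinate $u=1/x$ this is $\mathcal L(y/u^p)$, the standard sheaf with non-Lagrangian singular support (for $p>2$). For $z=(a,b;\alpha,\beta)$ one has
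$$T_z\mathcal F\simeq\mathcal F\otimes\mathcal L\big((b^{1/p}-\alpha)x+(a^p-\beta)y\big).$$
Hence $\Sigma(\mathcal F)=H(\mathbb K)+W(\mathbb O)$, where
$$H=\{b=\alpha^p,\ \beta=a^p\}.$$
The Lagrangian cells of $\Sigma(\mathcal F)$ have tangent group $H$. The differential form $d\alpha\wedge da+d\beta\wedge db$ is *nondegenerate* on $H$. Yet on $H\times H$ one has $\omega=\varphi-\varphi^p$ with $\varphi=\alpha a'-\alpha'a$, so $H$ is Lagrangian in the sense of 1.3. The theorem would thus be false for the Lie algebra of $H_c$.

**1.5.** The sheaves that occur on a Lagrangian cell have a simple form. Let $H$ be Lagrangian. A simple perverse sheaf $\mathcal P$ on $V_\kappa$ is *$H$-Gaussian* if the following holds after replacing $(\mathcal P,H)$ by $(\Phi\mathcal P,\sigma H)$ for some partial Fourier transform.

- The projection $\pi:H\to V_\kappa$ is an isogeny, and $\mathcal P=\mathcal E[n]$ for a local system $\mathcal E$.
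- $\pi^*\mathcal E$ is a sum of copies of a rank one local system $\mathcal M$.
- $\tau_w^*\mathcal M\simeq\mathcal M\otimes\mathcal L(\alpha\pi)$ for all $w=(a,\alpha)\in H(\kappa)$.

**Theorem.** *Let $z$ lie in a Lagrangian cell $c$. After a finite extension of $\Lambda$, every simple perverse constituent of $\Psi_z\mathcal F$ is $H_c$-Gaussian.*

The proof is in 4.4.

**1.6.** Let $V'$ be another affine space and put $W'=T^*V'$. For $\mathcal K\in D(V'\times V)$ put $\mathcal K\circ\mathcal F=\mathrm{pr}_{1!}(\mathcal K\otimes \mathrm{pr}_2^*\mathcal F)$.

**Theorem.** *Let $\mathcal K,\mathcal F$ be defined over $K$, and let $z'\in W'(\mathbb K)$. Suppose that*
$$\{z\in\Sigma(\mathcal F):(z',z^-)\in\Sigma(\mathcal K)\}$$
*consists of finitely many cells, with representatives $z_1,\dots,z_r$, $r\ge0$. Then*
$$\Psi_{z'}(\mathcal K\circ\mathcal F)\simeq\bigoplus_{i=1}^r\Psi_{(z',z_i^-)}\mathcal K\circ\Psi_{z_i}\mathcal F .$$

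When $V'$ is a point, this writes $R\Gamma_c(V_K,\mathcal K\otimes\mathcal F)$ as a direct sum over the common cells of $\Sigma(\mathcal K)^-$ and $\Sigma(\mathcal F)$. The case $r=0$ gives estimates that need no hypothesis at all.

**Corollary.** *(i) $\Sigma(\mathcal K\circ\mathcal F)$ is contained in*
$$\Sigma(\mathcal K)\circ\Sigma(\mathcal F):=\{z':(z',z^-)\in\Sigma(\mathcal K)\text{ for some }z\in\Sigma(\mathcal F)\}.$$

*(ii) Every point of $\Sigma(\mathcal F\otimes\mathcal G)$ has the form $(a,\beta+\alpha)$ with $(a,\alpha)\in\Sigma(\mathcal F)$ and $(a,\beta)\in\Sigma(\mathcal G)$. The same holds for $\mathcal Hom(\mathcal F,\mathcal G)$ with $(a,\beta-\alpha)$.*

*(iii) Let $f:V_K\to V'_K$ be any morphism, with graph $\Gamma$. Then $\Sigma(f_!\mathcal F)$ and $\Sigma(f_*\mathcal F)$ lie in $\Sigma(\Lambda_\Gamma)\circ\Sigma(\mathcal F)$. The transposed graph gives the same bound for $f^*$ and $f^!$.*

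*(iv) If the stalk of $\mathcal F$ at $a\in V(\mathbb K)$ is nonzero, then $(a,\alpha)\in\Sigma(\mathcal F)$ for some $\alpha$.*

The proofs are in §3.

*Remarks.* (i) The singular support admits no such bound. Take $m>1$ prime to $p$. On the $(t,y)$-plane, let $\mathcal F_c$ and $\mathcal G$ be the extensions by zero of $\mathcal L(y^{-m}+(t-c)/y)$ and $\mathcal L(-y^{-m})$. For every constant $c$, both singular supports are the union of the zero section and the conormal to $y=0$. But $SS(\mathcal F_c\otimes\mathcal G)$ contains the cotangent fiber at $(c,0)$.

(ii) Let $F$ be the partial Frobenius $x_1\mapsto x_1^p$. Then $T_zF^*\simeq F^*T_{\tilde z}$, where $\tilde z$ is obtained from $z$ by raising $a_1$ and $\alpha_1$ to the $p$-th power. So $z\in\Sigma(F^*\mathcal F)$ if and only if $\tilde z\in\Sigma(\mathcal F)$.

**1.7.** We now recover the singular support. Let $k$ be algebraically closed of characteristic $p$, and let $\mathcal F\in D(V_k)$. Denote by $S(\mathcal F)\subset V\times P(V^\vee)$ the projectivization of $SS(\mathcal F)$. Take for $K$ the algebraic closure of $k(\varepsilon)$, with a valuation that is trivial on $k$ and has $0<|\varepsilon|<1$. Let $\mathcal F^\varepsilon\in D(V_K)$ be the pullback of $\mathcal F$ by $x\mapsto\varepsilon x$.

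Call the cell of $(a,\alpha)$ *remote* if $|\varepsilon a|\le1$ and $|\alpha|>|\varepsilon|^{-N}$ for all $N$. Its *limit* is the point of the $k$-scheme $V\times P(V^\vee)$ given by the reductions of $\varepsilon a$ and of the line spanned by $\alpha$.

**Theorem.** *The limit of every remote cell of $\Sigma(\mathcal F^\varepsilon)$ lies in $S(\mathcal F)$. The limits of the remote Lagrangian cells of $\Sigma(\mathcal F^\varepsilon)$ are dense in $S(\mathcal F)$.*

The proof is in §5. By [B] 2.5, the singular support of a sheaf on a smooth affine variety is determined by that of its direct image under a closed embedding into $V$. So the theorem describes all singular supports over $k$.

The phase support depends on the linear structure of $V$ and on the lattice $V(\mathbb O)$. Other scales are reached by rescaling the sheaf, as above. We do not construct an intrinsic version on a general smooth variety.

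*Questions.* (i) Which unions of cells are phase supports? (ii) Is there an index formula that extends Theorem 1.6 to infinite intersections?

## 2 Lemmas on nearby cycles

**2.1.** Let $R$ be the valuation ring of a valued field $L$. Schemes over $R$ are taken separated and of finite presentation. For flat $R$-schemes, finite type implies finite presentation. We abbreviate "universally locally acyclic" to ULA. We need the following results of [HS].

(a) (Theorem 1.7.) Let $j:X_L\to X$ be the generic fiber. Then $j^*$ is an equivalence from the category of sheaves on $X$ that are ULA over $R$ to $D(X_L)$. Its inverse is $j_*$.

(b) (Proposition 1.8.) A sheaf that is ULA over a filtered colimit of base rings comes from a ULA sheaf over one of them.

(c) (Theorem 1.6.) A sheaf is ULA over a base if, after every base change to such an $R$ of rank one, its restriction to the special fiber maps isomorphically to its nearby cycles.

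By (a), $\Psi\mathcal F$ is the special fiber of the unique ULA extension of $\mathcal F$. The functor $\Psi$ commutes with extensions of valued fields, proper direct images, smooth pullbacks, duality and exterior products. It is left exact for the standard t-structure.

If $f:X\to Y$ is an $R$-morphism, $\mathcal G\in D(X)$ is ULA over $Y$, and $\mathcal B\in D(Y_L)$, then
$$\Psi(\mathcal G\otimes f^*\mathcal B)\simeq\mathcal G\otimes f^*\Psi\mathcal B\tag{2.1.1}$$
on the special fiber. This is the projection formula for $j_*$ and a ULA sheaf (see [D], Appendice, 2.10, and [LZ]).

**2.2.** *Composite valuations.* Let $R\subset R^\circ$ be valuation rings of $L$. The residue field of $R^\circ$ is a valued field whose valuation ring $\bar R$ is the image of $R$. Restricting a ULA extension over $R$ to $R^\circ$ and to $\bar R$, we get
$$\Psi_R\simeq\Psi_{\bar R}\,\Psi_{R^\circ}.\tag{2.2.1}$$

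We use this as follows. Let $K'$ be a valued field with residue field $\kappa'$. Let $\kappa''$ be a valued extension, of finite transcendence degree, of the trivially valued field $\kappa'$. The algebraic closure $K''$ of a suitable Gauss extension of $K'$ has a valuation ring $R^\circ$ with residue field $\kappa''$. Give $K''$ the valuation whose ring $R\subset R^\circ$ is the preimage of the valuation ring of $\kappa''$. We call $K''$ the *refinement of $K'$ by $\kappa''$*.

It is a valued extension of $K'$. One has $|u|<|b|$ for all $u\in R^\circ$ and all $b\in K'$ with $|b|>1$. In particular the subgroups $|\kappa''^\times|$ and $|K'^\times|$ of its value group meet trivially.

**2.3. Lemma.** *The functor $\Psi$ commutes with partial Fourier transforms.*

*Proof.* Consider the transform in the last variable of $X\times\mathbb A^1$. Extend the given sheaf by zero to $X\times\mathbb P^1$, and extend $\mathcal L(-xy)$ by zero to $\mathbb P^1\times\mathbb A^1$. The latter extension is ULA over $\mathbb P^1$ by [KL] 2.4.4. Apply (2.1.1), then take the proper direct image along $\mathbb P^1$. $\square$

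*Proof of Lemma 1.2.* A substitution gives $\Phi_iT_z\simeq T_{\sigma_iz}\Phi_i$. Also $\mathbb DT_z\simeq T_{z^-}\mathbb D$. The three formulas follow.

On the line, $T_z\delta_0\simeq\delta_{-a}$, so $\Sigma(\delta_0)=\{|a|\le1\}$. By Fourier transform, $\Sigma(\Lambda)=\{|\alpha|\le1\}$. This settles coordinate subspaces. Any $Y$ is moved to one by $GL_n(O)$, and $\Sigma$ is equivariant for that group. $\square$

**2.4. Lemma.** *Let $\mathcal G\neq0$ be a sheaf on $V$ over an algebraically closed field. Some partial Fourier transform of $\mathcal G$ is nonzero at the generic point.*

*Proof.* Replace $\mathcal G$ by a transform whose support has the largest possible dimension $d$. Suppose $d<n$, and let $Y$ be a $d$-dimensional component of the support. It is not stable under translations along all the axes. So the projection that forgets some $x_i$ is generically finite on $Y$.

Consider the line over a geometric generic point of the image of $Y$. The restriction of $\mathcal G$ to it is nonzero. It has finite support, since otherwise the support of $\mathcal G$ would have dimension $>d$. Its Fourier transform is therefore nonzero at every point of the line. Hence the support of $\Phi_i\mathcal G$ has dimension $>d$, a contradiction. $\square$

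**2.5. Lemma.** *The set $\Sigma(\mathcal F)$ is $K$-definable.*

*Proof.* Fix $z\in W(\mathbb K)$. By 2.1(b), the ULA extension of $T_z\mathcal F$ comes from a ULA sheaf $\mathcal G$ on $V_A$, where $A\subset\mathbb O$ is a finitely generated $O$-algebra. After enlarging $A$ there is a nonzero $s\in A$ such that $z$, and the isomorphism $\mathcal G\simeq T_z\mathcal F$, are defined over $A_K[1/s]$. The set $C\subset\operatorname{Spec}A$ of points where the fiber of $\mathcal G$ is nonzero is constructible.

Let $\varphi:A_K[1/s]\to\mathbb K$ be a $K$-homomorphism with $\varphi(A)\subset\mathbb O$, and let $\bar\varphi:A\to\kappa$ be its reduction. By 2.1(a), $\Psi_{\varphi(z)}\mathcal F$ is the fiber of $\mathcal G$ at $\bar\varphi$. So the points $\varphi(z)$ with $\bar\varphi\in C$ form a $K$-definable subset of $\Sigma(\mathcal F)$. Those with $\bar\varphi\notin C$ form a $K$-definable subset of its complement. One of these two sets contains $z$.

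As $z$ varies, these sets cover $W(\mathbb K)$. A finite subcover proves the lemma. $\square$

**2.6.** The next lemma allows us to check vanishing one parameter value at a time. Let $X$ and $Y$ be $R$-schemes with $Y$ proper. Let $\mathcal A\in D((X\times Y)_L)$, and let $\bar y$ be a point of the special fiber of $Y$.

**Lemma.** *Suppose that $\Psi(\mathcal A|_{X\times y})=0$ for every point $y$ of $Y$, with values in a valued extension of $L$, that specializes to $\bar y$. Then $\Psi\mathcal A$ vanishes over $\bar y$.*

*Proof.* We use Noetherian induction on $Y_L$, replacing $Y$ by the closures of irreducible subvarieties of $Y_L$. So we may assume that $Y$ is integral and flat, and it is enough to treat $\mathcal A\otimes\Lambda_U$ for all sufficiently small dense open $U\subset Y_L$. Let $\Omega$ be an algebraic closure of $L(Y)$.

For each valuation ring $R'\supset R$ of $\Omega$, the sheaf $\mathcal A_\Omega$ has a ULA extension over $R'$. By 2.1(b), it comes from a ULA sheaf over a finitely generated $R$-subalgebra of $R'$. The space of all $R'$ is quasi-compact. So there are finitely many such algebras $A_i$, with ULA sheaves $\mathcal G_i$ on $X_{A_i}$, such that each $R'$ contains some $A_i$. We may choose the algebras so that $\operatorname{Frac}A_i$ contains $L(Y)$ and the isomorphism $\mathcal G_{i,\Omega}\simeq\mathcal A_\Omega$ is defined over it.

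Embed $\operatorname{Spec}A_i$ as an open subscheme of a projective $R$-scheme $P_i$. Let $Y'$ be the closure of $\operatorname{Spec}\Omega$ in $Y\times\prod P_i$. The map $\pi:Y'\to Y$ is proper and generically finite. Every point of $Y'$ is the center of some $R'$, so the preimages $Y'_i$ of the $\operatorname{Spec}A_i$ cover $Y'$. For small $U$, the map $U'=\pi^{-1}U\to U$ is finite surjective, and $\mathcal G_i\simeq\pi^*\mathcal A$ over $U'\cap Y'_i$.

Let $\mathcal B$ be a sheaf on $Y'_L$ that vanishes outside $U'$. By (2.1.1),
$$\Psi(\pi^*\mathcal A\otimes\mathcal B)\simeq\mathcal G_i\otimes\Psi\mathcal B\quad\text{over }Y'_i.$$
Take $\bar y'\in Y'_i$ above $\bar y$, and $R'$ centered at $\bar y'$. The geometric fiber of $\mathcal G_i$ at $\bar y'$ is $\Psi_{R'}(\mathcal A_\Omega)$, which is zero by hypothesis. By proper base change, $\Psi(\mathcal A\otimes\pi_*\mathcal B)$ vanishes over $\bar y$.

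Finally, iterating the injections $\mathcal C\to\pi_*\pi^*\mathcal C$ gives a right resolution of $\Lambda_U$ by sheaves of the form $\pi_*\mathcal B$. So for every $m$ we have $\Psi(\mathcal A\otimes\Lambda_U)\simeq\Psi(\mathcal A\otimes\mathcal C_m)[-m]$ over $\bar y$, with $\mathcal C_m$ concentrated in degree zero. Since $\Psi$ is left exact, this complex is zero. $\square$

## 3 The stationary phase formula

**3.1.** We first treat restriction to a linear subspace. Let $U=\mathbb A^m$ have coordinate $u$, and let $\mathcal H\in D((V'\times U)_{\mathbb K})$. Put $\mathcal H_\beta=\mathcal H\otimes\mathcal L(-\beta u)$ for $\beta\in U^\vee$.

**Proposition.** *Suppose that the $\beta\in U^\vee(\mathbb K)$ with $\Psi\mathcal H_\beta\ne0$ form finitely many classes modulo $U^\vee(\mathbb O)$, with representatives $\beta_1,\dots,\beta_r$. Then*
$$\Psi(\mathcal H|_{u=0})\simeq\bigoplus_i(\Psi\mathcal H_{\beta_i})|_{u=0}.$$

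*Proof.* The sheaf $\mathcal H$ and the $\beta_i$ are defined over a field of finite transcendence degree over $K$. So, by 1.1, the hypothesis persists over every valued extension of $\mathbb K$.

Compactify $U^\vee$ to $\mathbb P^m$. Let $Y$ be the closure of $\mathbb P^m_{\mathbb K}$ in $(\mathbb P^m_{\mathbb O})^r$, embedded by the translations $\beta\mapsto\beta-\beta_i$. If $r=0$, take $Y=\mathbb P^m_{\mathbb O}$. Let $Y_i\subset Y$ be the preimage of $\mathbb A^m_{\mathbb O}$ under the $i$-th projection.

For $j\ne i$ we have $|\beta_i-\beta_j|>1$. So translation by $\beta_i-\beta_j$ extends to a morphism $\mathbb A^m_{\mathbb O}\to\mathbb P^m_{\mathbb O}$ that sends the special fiber to infinity. Hence $Y_i\simeq\mathbb A^m_{\mathbb O}$, with coordinate $\gamma=\beta-\beta_i$, and the special fibers of the $Y_i$ are disjoint. A point $\beta$ specializes into $Y_i$ exactly when $|\beta-\beta_i|\le1$.

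Put $X=V'\times U$. Let $\mathcal A$ be $\mathcal H\otimes\mathcal L(-\beta u)$, extended by zero to $(X\times Y)_{\mathbb K}$. By 2.6, $\Psi\mathcal A$ vanishes outside the open sets $(X\times Y_i)_\kappa$. On the $i$-th of them it equals $\Psi\mathcal H_{\beta_i}\otimes\mathcal L(-\gamma u)$.

Now take the direct image to $X$, which commutes with $\Psi$. The compactly supported direct image of $\mathcal L(-\beta u)$ along $\beta$ is $\delta_{u=0}(-m)[-2m]$. Using this on the generic fiber and on each $Y_{i,\kappa}$ gives the formula. $\square$

**3.2.** *Proof of Theorem 1.6.* Enlarge $K$ and replace $\mathcal K$ by $T_{(z',0)}\mathcal K$, so that $z'=0$.

Define an equivalence $\Theta$ on sheaves on $V'\times V\times V$ as follows. Pull back by $(x',x,u)\mapsto(x',x,x+u)$. Then apply the Fourier transform in $x$ with kernel $\mathcal L(-\eta x)$ and no shift. By 2.3, $\Theta$ commutes with $\Psi$.

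Put $\mathcal H=\Theta(\mathcal K\boxtimes\mathcal F)$. By proper base change, $\mathcal H|_{\eta=u=0}\simeq\mathcal K\circ\mathcal F$. The same formula holds for sheaves over $\kappa$. For $z=(a,\alpha)$, the substitution $x\mapsto x-a$ gives
$$\Theta(T_{(0,z^-)}\mathcal K\boxtimes T_z\mathcal F)\simeq\mathcal H\otimes\mathcal L(\eta a-\alpha u).$$
Therefore
$$\Psi(\mathcal H\otimes\mathcal L(\eta a-\alpha u))\simeq\Theta(\Psi_{(0,z^-)}\mathcal K\boxtimes\Psi_z\mathcal F).$$
This is nonzero exactly on the cells of $z_1,\dots,z_r$. As $z$ varies, $\eta a-\alpha u$ runs over all linear forms in $(\eta,u)$. Apply 3.1 to the variables $(\eta,u)$. $\square$

**3.3.** *Proof of Corollary 1.6.* Assertion (i) is the case $r=0$ of the theorem.

For the tensor product, apply (i) to $\mathcal F\boxtimes\mathcal G$ and the constant sheaf on the small diagonal of $V^3$, whose phase support is given by 1.2. For $\mathcal Hom$, use $\mathcal Hom(\mathcal F,\mathcal G)\simeq\mathbb D(\mathcal F\otimes\mathbb D\mathcal G)$.

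The functors $f_!$ and $f^*$ have kernel $\Lambda_\Gamma$. Since $\Gamma$ is smooth, $\Sigma(\Lambda_\Gamma)^-=\Sigma(\Lambda_\Gamma)$. So duality gives the same bounds for $f_*$ and $f^!$.

For (iv), enlarge $K$ so that $a$ is rational, and take $V'$ a point and $\mathcal K=\delta_a$. $\square$

## 4 Tangent groups and the Heisenberg relation

The proof of Theorem 1.4(i) runs as follows. Choose a subvariety of least dimension that meets a cell, and move a point generically along it inside the cell. By minimality, the field of definition of the point acquires no new residues. So the nearby cycles do not change along the motion, although the motion acts on them by the functors $T_w$. These functors then fix a simple object, and (1.2.1) forces their commutators to be trivial.

**4.1.** Let $c$ be a cell. Choose an irreducible closed $Y\subset W_K$ of dimension $d=\dim c$ that meets $c$, and a point $z\in Y(\mathbb K)\cap c$. The closure of $Y_{\mathbb K}-z$ is integral and flat over $\mathbb O$. So $Y_z$ has pure dimension $d$ (EGA IV 14.3.10). By flatness, the formation of the sets $Y_z$ commutes with extensions of valued fields.

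Let $E$ be an irreducible component of $Y_z$. Take a valuation of $\mathbb K(Y)$ centered at the generic point of $E$. It gives a valued extension $\mathbb K_1$ of $\mathbb K$, with residue field $\kappa_1$, and a point $z_1\in Y(\mathbb K_1)$. The difference $z_1-z$ is integral, and its reduction $w_1\in E(\kappa_1)$ is generic over $\kappa$. Let $K_1$ be the algebraic closure of $K(z_1)$ in $\mathbb K_1$.

**Lemma.** *The residue field of $K_1$ is contained in $\kappa$.*

*Proof.* Suppose not. As $\kappa$ is algebraically closed, some $f=P(z_1)/Q(z_1)$ with $P,Q\in K[W]$ is integral and has residue transcendental over $\kappa$. Consider the $\mathbb K$-definable subset of the line
$$D=\{P(y)/Q(y):\ y\in Y,\ |y-z|\le1,\ Q(y)\ne0\}.$$
Its set of $\mathbb K_1$-points contains $f$.

By quantifier elimination, $D$ is a Boolean combination of conditions $|A(t)|\le|B(t)|$ with $A,B\in\mathbb K[t]$. Now $|A(t)|$ equals the Gauss norm of $A$ for $t=f$. The same is true for all $t\in\mathbb O$ outside finitely many residue classes. So $D$ contains all $t\in\mathbb O$ outside finitely many residue classes. In particular it contains some $t\in\overline{\mathbb F}_p\subset K$.

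Thus $c$ meets the $K$-subvariety $Y\cap\{P=tQ\}$. This subvariety does not contain $z_1$, so it has dimension $<d$. That contradicts the choice of $Y$. $\square$

*Proof of Proposition 1.3.* Let $Y'\subset W_K$ be any closed subset. The set $(Y'_z)_{\kappa_1}-w_1=Y'_{z_1}$ can be computed over $K_1$. By the lemma it is defined over $\kappa$. Hence $Y'_z-w$ is independent of $w$ for $w$ in a dense open subset of $E$. The stabilizer of $Y'_z$ is closed, so it contains $E-E$.

This holds for all $Y'$, and $E-E$ is irreducible and contains $0$. So $E-E\subset H_c$. Conversely, the connected group $H_c$ preserves $Y_z$, and therefore preserves $E$. So $E$ is a coset of $H_c$, and $\dim H_c=d$. $\square$

**4.2. Proposition.** *Let $z\in c$, and let $\mathcal P$ be a simple perverse constituent of $\Psi_z\mathcal F$. Then $T_w\mathcal P\simeq\mathcal P$ for every point $w$ of $H_c$ with values in an algebraically closed extension of $\kappa$.*

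*Proof.* By (1.2.1) the assertion does not depend on the choice of $z\in c$. Take $z$ as in 4.1. Over $\kappa_1$ we have
$$T_{w_1}\Psi_z\mathcal F\simeq\Psi_{z_1}\mathcal F .$$
The right side can be computed over $K_1$, so by Lemma 4.1 it comes from a sheaf on $V_\kappa$. Simple perverse sheaves stay simple under extensions of algebraically closed fields. Therefore $T_{w_1}\mathcal P\simeq\mathcal P'_{\kappa_1}$ for some simple $\mathcal P'$ on $V_\kappa$.

This isomorphism is defined over a finitely generated $\kappa$-subalgebra of $\kappa_1$ whose spectrum dominates $E$. So $T_w\mathcal P\simeq\mathcal P'$ for all geometric points $w$ of a dense open $E^\circ\subset E$. Since $E$ is a coset of $H_c$, every geometric point of $H_c$ is a difference of two points of $E^\circ$. $\square$

**4.3.** *Proof of Theorem 1.4(i).* Let $z\in c\subset\Sigma(\mathcal F)$, and put $H=H_c$. A finite extension of $\Lambda$ does not change $\Sigma(\mathcal F)$. So we may assume that every simple constituent $\mathcal P$ of $\Psi_z\mathcal F$ has $\operatorname{End}\mathcal P=\Lambda$. Fix one.

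Let $\eta$ be the generic point of $H$, and $\bar\eta$ a geometric point above it. Both $\mathcal P$ and $T_\eta\mathcal P$ are sheaves on $V_\eta$. By 4.2,
$$M=\operatorname{Hom}_{V_{\bar\eta}}(\mathcal P,T_\eta\mathcal P)$$
is a one-dimensional representation of the Galois group of $\eta$.

Let $w\in H(\kappa)$. The equivalence $T_w$ and an isomorphism $T_w\mathcal P\simeq\mathcal P$ are defined over $\kappa$. So (1.2.1) gives isomorphisms of Galois modules
$$M\simeq\operatorname{Hom}(T_w\mathcal P,T_wT_\eta\mathcal P)\simeq\operatorname{Hom}(T_w\mathcal P,T_\eta T_w\mathcal P)\otimes\mathcal L(\omega(w,\eta))\simeq M\otimes\mathcal L(\omega(w,\eta)).$$
Thus $\mathcal L(\omega(w,\cdot))$ is trivial at $\eta$, and hence on the smooth variety $H$. So $H$ is isotropic.

By 2.4, after replacing $(\mathcal P,H)$ by $(\Phi\mathcal P,\sigma H)$, the sheaf $\mathcal P$ is generically $\mathcal E[n]$ for a nonzero local system $\mathcal E$. If $(0,\alpha)\in H(\kappa)$, then $\mathcal E\otimes\mathcal L(\alpha x)\simeq\mathcal E$. So $\mathcal L(\alpha x)$ is a constituent of $\mathcal End\,\mathcal E$. The sheaves $\mathcal L(\alpha x)$ are pairwise distinct at the generic point, so there are finitely many such $\alpha$.

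Hence $\pi:H\to V_\kappa$ has finite kernel, and $\dim c=\dim H\le n$. $\square$

**4.4.** *Proof of Theorem 1.5.* Keep the notation from the end of 4.3, and suppose $\dim H=n$. Then $\pi$ is an isogeny. The largest open set on which $\mathcal P$ is lisse is stable under translations by $\pi(H)=V_\kappa$. So $\mathcal P=\mathcal E[n]$ with $\mathcal E$ lisse everywhere.

Form $M$ for this pair $(\mathcal P,H)$. Evaluation is an isomorphism $M\otimes\mathcal P\to T_\eta\mathcal P$ on $V_\eta$. Its stalk at $x=0$ identifies $(\pi^*\mathcal E)_\eta$ with $M\otimes\mathcal E_0$, where the Galois group acts trivially on $\mathcal E_0$. Since $H$ is smooth, $M$ extends to a rank one local system $\mathcal M$, and $\pi^*\mathcal E$ is a sum of copies of it.

For $w=(a,\alpha)\in H(\kappa)$ we have $\tau_a^*\mathcal E\simeq\mathcal E\otimes\mathcal L(\alpha x)$ by 4.2. Pulling back by $\pi$ gives the required identity for $\mathcal M$. $\square$

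**4.5.** *Proof of Theorem 1.4(ii) and (iii).* By (i), $\Sigma(\mathcal F)$ is covered by the $K$-definable sets $Y(\mathbb K)+W(\mathbb O)$ with $\dim Y\le n$. By 2.5 it is $K$-definable, so finitely many of them suffice. This proves (ii).

Nonemptiness in (iii) follows from Corollary 1.6(iv). Let $z$ and $b$ be given. Let $K'$ be the algebraic closure of $K(z,b)$, with residue field $\kappa'$, and compute $\mathcal G=\Psi_z\mathcal F$ over $K'$. By 2.3 and 2.4 we may assume that $\mathcal G$ is nonzero at the generic point.

Choose a valued extension $\kappa''$ of the trivially valued $\kappa'$, and $\bar a\in V(\kappa'')$, such that the values $|\bar a_i|$ are $>1$ and multiplicatively independent. Then $\bar a$ is generic over $\kappa'$, so $\mathcal G_{\bar a}\ne0$. Apply Corollary 1.6(iv) over the base field $\kappa'$. After enlarging $\kappa''$, we get $\bar w=(\bar a,\bar\alpha)$ with $\Psi(T_{\bar w}\mathcal G)\ne0$.

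Let $K''$ be the refinement of $K'$ by $\kappa''$, embedded in $\mathbb K$ over $K'$. Lift $\bar w$ to $w\in W(R^\circ)$. Then $|w|<|b|$, and $z'=z+w$ lies in $\Sigma(\mathcal F)$ by (2.2.1).

Let $y$ be any point of the cell of $z'$. The first $n$ coordinates of $y-z$ have absolute values $|\bar a_i|$, which are independent modulo $|K'^\times|$. So these coordinates are algebraically independent over $K'$. Thus the cell of $z'$ has dimension $\ge n$, and by (i) it is Lagrangian. $\square$

## 5 The singular support as a limit

We work in the setting of 1.7. All valuations are trivial on $k$.

**5.1.** Let $q$ be the map that sends $(x,[\xi])\in V\times P(V^\vee)$ to the hyperplane through $x$ with conormal $\xi$, viewed as a point of the dual projective space. We need one fact from [B]:

*$S(\mathcal F)$ is the complement of the largest open set on which the pullback of $\mathcal F$ is ULA for $q$.*

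To obtain it, extend $\mathcal F$ to $\mathbb P^n$, apply [B] 3.2 to its Radon transform, and use [B] 3.3 and 1.6.1(i).

For a nonzero covector $\alpha$ over a valued field, let $[\alpha]$ be the reduction of the line it spans.

**Proposition.** *The set $S(\mathcal F)$ is the closure of the set of points $(x,[\alpha])$, where $\alpha$ is a covector over a valued extension of $k$ with $|\alpha|>1$, and $\Psi(T_{(0,\alpha)}\mathcal F)$ has nonzero stalk at $x$.*

*Proof.* Write $\alpha=\lambda\xi$ with $|\xi|=1$ and $|\lambda|>1$. Let $R$ be the valuation ring. The linear map $\xi:V_R\to\mathbb A^1_R$ is a base change of $q$. So if $(x,[\alpha])\notin S(\mathcal F)$, then $\mathcal F$ is ULA for $\xi$ near $x$. There (2.1.1) and Lemma 1.2 give
$$\Psi(T_{(0,\alpha)}\mathcal F)\simeq\mathcal F\otimes\xi^*\Psi\mathcal L(-\lambda u)=0 ,$$
where $u$ is the coordinate on $\mathbb A^1$. So the closure lies in $S(\mathcal F)$.

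Let $\Omega$ be the complement of the closure. We check that $\mathcal F$ is ULA for $q$ on $\Omega$, using 2.1(c). Take a hyperplane over a rank one valuation ring $R$. If it reduces to the hyperplane at infinity, then $\Omega_R$ has empty special fiber and there is nothing to check. Otherwise its equation is $f=\xi x+b=0$ with $|\xi|=1$ and $b\in R$. Put
$$X=\{x\in V_R:(x,[\xi])\in\Omega\},$$
so that $\Omega_R=X\cap\{f=0\}$.

Let $\mathcal A$ be the extension by zero of $\mathcal F\otimes\mathcal L(\lambda f)$ from $X\times\mathbb A^1$ to $X\times\mathbb P^1$. On $X\times\mathbb A^1$ it is ULA over $R$, since $\mathcal F$ comes from $k$ ([D] 2.16). For $|\lambda|>1$ we have $\Psi(\mathcal A|_{X\times\lambda})=0$ by the definition of $\Omega$. By 2.6, $\Psi\mathcal A$ vanishes over the point $\infty$ of the special fiber.

So $\mathcal A=j_*j^*\mathcal A$, and $\mathcal A$ is ULA over $R$. Its direct image to $X$ is then ULA as well. That direct image is $\mathcal F|_{\Omega_R}(-1)[-2]$. $\square$

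**5.2.** *Proof of Theorem 1.7.* (i) Let $z=(a,\alpha)$ lie in a remote cell of $\Sigma(\mathcal F^\varepsilon)$. Put $R^\circ=\mathbb O[1/\varepsilon]$. The map $m(y)=\varepsilon a+\varepsilon y$ is an automorphism of $V$ over $R^\circ$, and
$$T_z\mathcal F^\varepsilon\simeq m^*T_{(0,\alpha/\varepsilon)}\mathcal F .$$
Put $\mathcal G=\Psi_{R^\circ}(T_{(0,\alpha/\varepsilon)}\mathcal F)$, and let $\bar R$ be the image of $\mathbb O$ in the residue field of $R^\circ$. By (2.2.1), $\Psi_{\bar R}(m^*\mathcal G)\ne0$. So the support of $m^*\mathcal G$ contains a point $y$ that is integral over some extension of $\bar R$.

The covector $\alpha/\varepsilon$ is not integral over $R^\circ$. By 5.1, the pair formed by $m(y)$ and the $R^\circ$-reduction of the line of $\alpha$ lies in $S(\mathcal F)$. This pair specializes to the limit of the cell, and $S(\mathcal F)$ is closed. So the limit lies in $S(\mathcal F)$.

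(ii) Conversely, take a point as in Proposition 5.1. We can represent it by $x\in V(K')$ and $\alpha\in V^\vee(K')$, where $K'$ is a valued field of finite transcendence degree over $k$, $|x|\le1$ and $|\alpha|>1$. The sheaf $\mathcal G=\Psi(T_{(x,\alpha)}\mathcal F)$ has nonzero stalk at $0$.

Choose a valued extension $\kappa''$ of the trivially valued residue field of $K'$, with an element $\bar\varepsilon$ such that $0<|\bar\varepsilon|<1$. The rescaled sheaf $\mathcal G^{\bar\varepsilon}$ also has nonzero stalk at $0$. By Corollary 1.6(iv), after enlarging $\kappa''$ we have $\Psi(T_{(0,\bar\gamma)}\mathcal G^{\bar\varepsilon})\ne0$ for some $\bar\gamma$.

Form the refinement $K''$ of $K'$ by $\kappa''$, and lift $\bar\varepsilon,\bar\gamma$ to $\varepsilon,\gamma$ over $R^\circ$. The algebraic closure of $k(\varepsilon)$ in $K''$ is isomorphic to $K$ as a valued extension of $k(\varepsilon)$. So we may embed $K''$ in $\mathbb K$ over $K$. For $z=(x/\varepsilon,\ \varepsilon\alpha+\gamma)$ we have
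$$T_z\mathcal F^\varepsilon\simeq T_{(0,\gamma)}\big((T_{(x,\alpha)}\mathcal F)^\varepsilon\big).$$
So $z\in\Sigma(\mathcal F^\varepsilon)$ by (2.2.1).

By 2.2, $|\alpha|$ exceeds $|\gamma/\varepsilon|$ and every $|\varepsilon|^{-N}$. So the cell of $z$ is remote, and its limit is the given point. Theorem 1.4(iii) with $b=1/\varepsilon$ gives a Lagrangian cell of $\Sigma(\mathcal F^\varepsilon)$ at distance $<|\varepsilon|^{-1}$ from $z$. It is remote and has the same limit. $\square$

## References

[AS1] A. Abbes, T. Saito, *Analyse micro-locale ℓ-adique en caractéristique p>0: le cas d'un trait*, Publ. RIMS 45 (2009).

[AS2] A. Abbes, T. Saito, *Ramification and cleanliness*, Tohoku Math. J. 63 (2011).

[B] A. Beilinson, *Constructible sheaves are holonomic*, Selecta Math. 22 (2016), 1797–1819.

[Bo] M. Boyarchenko, *Characters of unipotent groups over finite fields*, arXiv:0712.2614.

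[Da] S. Datta, *Metric groups attached to skew-symmetric biextensions*, arXiv:0809.5082.

[D] P. Deligne, *Théorèmes de finitude en cohomologie ℓ-adique*, with an appendix by L. Illusie, in SGA 4½.

[G] O. Gabber, *The integrability of the characteristic variety*, Amer. J. Math. 103 (1981).

[HS] D. Hansen, P. Scholze, *Relative perversity*, arXiv:2109.06766.

[HHM] D. Haskell, E. Hrushovski, D. Macpherson, *Stable domination and independence in algebraically closed valued fields*, arXiv:math/0511310.

[KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[KL] N. Katz, G. Laumon, *Transformation de Fourier et majoration de sommes exponentielles*, Publ. Math. IHÉS 62 (1985).

[L] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).

[LZ] Q. Lu, W. Zheng, *Categorical traces and a relative Lefschetz–Verdier formula*, Forum Math. Sigma 10 (2022).

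[PS] Y. Peterzil, S. Starchenko, *Topological groups, μ-types and their stabilizers*, arXiv:1409.5355.

[P] A. Polishchuk, *Analogue of Weil representation for abelian schemes*, arXiv:alg-geom/9712021.

[S] T. Saito, *The characteristic cycle and the singular support of a constructible sheaf*, Invent. Math. 207 (2017), 597–695.

[SXY] T. Saito, J. Xiong, E. Yang, *Singular supports, characteristic cycles, and microlocalization of constructible sheaves*, arXiv:2609.06625.

[Y] J. Ye, *A note on μ-stabilizers in ACVF*, arXiv:1910.02888.
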